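\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,amscd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]
\newtheorem*{remark}{Remark}

\newenvironment{claimproof}{\par\noindent\emph{Proof of Claim.} }{\hfill$\lozenge$\par\smallskip}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{One-Relator Kleinian Groups with Torsion}
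\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which one-relator groups with torsion are Kleinian groups.
If $w$ is an element of a free group $F$ that is not a proper power and
$n\geq 2$, then $F/\ncl{w^n}$ is isomorphic to a discrete subgroup of
$\PSL_2(\CC)$ if and only if $w$ is represented by a simple closed curve
on the boundary of an orientable handlebody. In particular, the property
is decidable and does not depend on $n$.

The proof rests on a new Euler characteristic inequality for surfaces that
bound powers of $w$. As an application, when the group does not split over
a virtually cyclic subgroup we determine from the relator whether its
boundary is a Sierpi\'nski carpet or a Menger curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group of finite rank $r\geq 2$. Let $w\in F$ be a
non-trivial element that is not a proper power, let $n\geq 2$, and let
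\[G=F/\ncl{w^n}.\]
Every finitely generated, non-cyclic one-relator group with torsion has this
form. Our aim is to determine when $G$ is \emph{Kleinian}, that is,
isomorphic to a discrete subgroup of $\PSL_2(\CC)$.

There is an evident source of examples.

\begin{definition}\label{def:geometric}
The element $w$ is \emph{geometric} if there are a handlebody $V$, possibly
non-orientable, an isomorphism $\pi_1(V)\cong F$, and a simple closed curve
$\gamma\subset\partial V$ representing the conjugacy class of $w$. It is
\emph{orientably geometric} if $V$ can be chosen to be orientable. It is
\emph{$n$--geometric} if it is geometric and either $n$ is even or $\gamma$
can be chosen to be two-sided.
\end{definition}

If $w$ is orientably geometric then we can attach to $V$, along $\gamma$, a
2--handle whose cocore is a cone axis of order $n$. The result is a
3--orbifold with fundamental group $G$. It has tunnel number one, in the
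sense that its singular set is an arc whose exterior is a handlebody. Our
main result is that there are no other examples.

\begin{theorem}\label{thm:kleinian}
The following are equivalent:
\begin{enumerate}
\item $G$ is isomorphic to a discrete subgroup of $\PSL_2(\CC)$.
\item $G$ is isomorphic to a convex cocompact subgroup of $\PSL_2(\CC)$.
\item $w$ is orientably geometric.
\end{enumerate}
\end{theorem}

Conditions (1) and (2) concern only the abstract group, while (3) concerns
the given presentation. Thus \emph{every} one-relator presentation of a
Kleinian group with torsion comes from a curve on a handlebody. There is no
restriction on the rank, and the exponent is not required to be large.

If we allow orientation to be reversed then the parity of $n$ plays a role.

\begin{theorem}\label{thm:general}
Suppose $w$ is not contained in a proper free factor of $F$. The following
are equivalent:
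\begin{enumerate}
\item $G$ acts smoothly, properly and cocompactly on a contractible
3--manifold with boundary.
\item $G$ is isomorphic to a convex cocompact subgroup of $\Isom(\HH^3)$.
\item $w$ is $n$--geometric.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:prelim} we introduce diagrams, their pushouts, and their
Whitehead graphs. In Section~\ref{sec:euler} we prove the Euler
characteristic inequality that is the main new ingredient. In
Section~\ref{sec:generation} we give a criterion for a subgroup of $F$ that
surjects onto $G$ to be all of $F$. The two theorems are proved in
Section~\ref{sec:actions}. Section~\ref{sec:applications} contains
applications to algorithms and to Gromov boundaries.

\subsection{First Examples}

\begin{example}\label{ex:commutator}
Let $F=\langle a,b\rangle$ and $w=aba^{-1}b^{-1}$. Then $G$ is the Fuchsian
group of a torus with one cone point of order $n$. The product of this
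2--orbifold with an interval has a singular arc whose exterior is a genus two
handlebody. Its boundary has two cone points. Deleting discs about them
leaves a surface $\Sigma$, a pair of one-holed tori, that maps to a rose so
that $\partial\Sigma$ runs over $w$ exactly twice.

Our task will be to find such a surface in an arbitrary 3--orbifold with
fundamental group $G$. A priori one must delete many more discs, with
boundaries labeled $w^{\pm n}$, before the boundary of the orbifold maps to
the rose.
\end{example}

\begin{example}
Let $F=\langle a,b,c\rangle$ and $w=bbaaccabc$. The Whitehead graph of $w$
is $K_{3,3}$, and Manning \cite{Man10} showed that $w$ is not geometric. By
Theorem~\ref{thm:kleinian}, none of the groups
$\langle a,b,c\mid (bbaaccabc)^n\rangle$ with $n\geq 2$ is Kleinian.
\end{example}

\subsection{Relators and Tunnels}

The underlying problem is whether a one-relator group that is the fundamental
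group of a 3--dimensional space must come from a Heegaard diagram with a
single curve. For knot groups this is the one-relator case of the conjecture
that two-generator knots have tunnel number one, see \cite{Ble94}.

In the presence of torsion it becomes a discreteness problem. The group $G$
has representations into $\PSL_2(\CC)$ in which $w$ has order $n$
\cite{BMS87,FinRos99}, and one asks when there is a faithful, discrete one.
Classifications are known for special families of two-generator Kleinian
groups, such as those with two parabolic generators \cite{AOPSY21} and
families with real trace parameters \cite{KliKop06}. As far as we know, the
general question was open even for $r=2$. The analogous question for K\"ahler
groups was answered by Biswas and Mj \cite{BisMj12}.

In a different direction, theorems of Wise \cite{Wis21} and Ha\"issinsky
\cite{Hai15} imply that $G$ is virtually Kleinian when its Gromov boundary is
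planar. They do not say for which relators this happens. On the side of the
free group, geometric words were characterized by Zieschang \cite{Zie65} in
terms of Whitehead graphs, and were related to planarity of a relative
boundary of $F$ by Otal \cite{Ota92} and Cashen \cite{Cas16}. We connect the
two sides in Section~\ref{sec:applications}.

Our argument uses $n\geq 2$ in an essential way, and it does not settle the
torsion-free problem. Nor do we classify the groups $G$ that are only
virtually Kleinian, except when $G$ has no virtually cyclic splitting.

\subsection{Outline of the Proof}

Suppose $G$ is one-ended and is the fundamental group of a compact aspherical
3--orbifold. After deleting some discs, the boundary of the orbifold becomes
a surface $\Sigma$ that maps to the rose with $\partial\Sigma$ covering $w$.
Choose the discs to minimize the total degree $N$ of this covering. The Euler
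characteristic of the boundary is twice that of $G$, which gives
\begin{equation}\label{eq:upper}
-\chi(\Sigma)\leq 2(r-1)+\frac{N-2}{n}.
\end{equation}

Louder and Wilton \cite{LouWil22}, extending a theorem of Duncan and Howie
\cite{DunHow91}, proved an inequality that in our situation reads
$-\chi(\Sigma)\geq (r-1)+(N-1)$. This forces $N=2$ when $n$ is large compared
to $r$, but not in general, because the rank appears with coefficient 1
rather than 2. We show in Theorem~\ref{thm:inequality} that for surfaces the
coefficient can be doubled. In our situation $N$ is even, and if $N\geq 4$
then
\[-\chi(\Sigma)\geq 2(r-1)+\frac N2.\]
This contradicts \eqref{eq:upper}, so $N=2$. The proof follows Louder and
Wilton in filtering cycle spaces by a stacking. The new step is to factor out
a subspace of cycles whose dimension is controlled by Whitehead graphs, and
then to use an averaging argument in the quotient.

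Once $N=2$, the boundary of $\Sigma$ can be glued to itself to give the
boundary of a handlebody $V$, together with a homomorphism $\pi_1(V)\to F$
taking a simple closed curve to $w$. A folding argument,
Proposition~\ref{prop:generation}, shows that this homomorphism is an
isomorphism.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and Notation}

Maps of graphs take vertices to vertices and edges to edges. We write
$V(\Gamma)$ and $E(\Gamma)$ for the sets of vertices and edges of $\Gamma$.
The \emph{rank} of a finite connected graph is $1-\chi(\Gamma)$.

Identify $F$ with the fundamental group of a rose $R$ with $r$ oriented
edges. The edges of any graph mapping to $R$ inherit orientations, and we
write $\iota e$ and $\tau e$ for the initial and terminal vertices of $e$.

We may assume $w$ is cyclically reduced. It is then represented by an
immersion $w\colon S\to R$, where $S$ is a circle with $|w|$ edges.

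\subsection{One-Relator Groups with Torsion}\label{sec:facts}

Let $X^{(1)}\to R$ be the regular cover with deck group $G$. Let
$\widetilde S$ be its pullback to $S$. Each component of $\widetilde S$ is a
circle that covers $S$ with degree $n$. Let $X$ be the 2--complex obtained
from $X^{(1)}$ by attaching one disc along each component of $\widetilde S$.
We use the following standard facts, see
\cite{Lyn50,New68,FKS72,LynSch77}.

\begin{enumerate}
\item[(G1)] The image of $w$ generates a malnormal subgroup of $G$ of order
$n$, and every finite subgroup is conjugate into it. In particular, $G$ has
no non-trivial finite normal subgroup.
\item[(G2)] $G$ is hyperbolic and virtually torsion-free.
\item[(G3)] $X$ is contractible. Hence $\chi(G)=1-r+\frac1n$.
\item[(G4)] $G$ is one-ended if and only if $w$ is not contained in a proper
free factor of $F$. (See \cite{FKS72} and
\cite[Proposition~II.5.13]{LynSch77}.)
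\end{enumerate}

By (G1), every non-trivial finite subgroup of $G$ fixes exactly one point of
$X$, the center of a 2--cell. Together with (G3), this says that $X$ is a
classifying space for proper actions: every proper $G$--CW--complex has an
equivariant map to $X$, unique up to equivariant homotopy.

If $p$ is a prime dividing $n$ then $G$ maps onto $(\ZZ/p)^r$, so:
\begin{enumerate}
\item[(G5)] $G$ cannot be generated by fewer than $r$ elements.
\end{enumerate}

\subsection{Diagrams and Pushouts}

The notions in this subsection are those of \cite{LouWil22}, with different
names.

\begin{definition}
A \emph{diagram of degree $N\geq 1$} is a commutative square of finite graphs
\[
\begin{CD}
P @>{\lambda}>> \Gamma\\
@V{\sigma}VV @VVV\\
S @>{w}>> R
\end{CD}
\]
in which $\sigma$ is an $N$--sheeted covering and $\lambda$ is surjective.
Neither $P$ nor $\Gamma$ need be connected.

The diagram is \emph{reduced} if no two distinct edges of $P$ have the same
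image in $\Gamma$ and also the same image in $S$. It is \emph{closed} if
every edge of $\Gamma$ has at least two preimages in $P$.
\end{definition}

A diagram determines two bipartite graphs. The graph $\cV$ has vertex set
$V(S)\sqcup V(\Gamma)$, and has an edge joining $\sigma(x)$ to $\lambda(x)$
for each $x\in V(P)$. The graph $\cE$ has vertex set $E(S)\sqcup E(\Gamma)$,
and has an edge joining $\sigma(x)$ to $\lambda(x)$ for each $x\in E(P)$.
Thus, the diagram is reduced if and only if $\cE$ has no multiple edges.

We have $\cE=\bigsqcup_{a\in E(R)}\cE_a$, where $\cE_a$ is the part lying
over the edge $a$. The incidence maps give maps of graphs
$\iota,\tau\colon\cE\to\cV$.

\begin{definition}
The \emph{pushout} of a diagram is the graph $\Theta$ whose vertices are the
components of $\cV$ and whose edges are the components of $\cE$, with
incidence maps induced by $\iota$ and $\tau$.
\end{definition}

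The maps from $S$ and $\Gamma$ to $R$ factor through surjections onto
$\Theta$, and these agree on $P$. In particular, $\Theta$ is connected. If the
diagram is reduced and closed then every component of $\cE$ contains at least
two elements of $E(S)$, so $S$ crosses every edge of $\Theta$ at least twice.

\subsection{Whitehead Graphs}

Let $C\to\Gamma$ be an immersion of a union of circles into a graph. Its
\emph{Whitehead graph} has a vertex for each end of each edge of $\Gamma$. It
has an edge for each vertex $x$ of $C$, joining the images of the two edge
ends at $x$. There are no loops, since the map is an immersion. The Whitehead
graph is a disjoint union of subgraphs, one \emph{at} each vertex of
$\Gamma$.

\begin{definition}
A \emph{surface diagram} is a diagram in which the Whitehead graph of
$\lambda$ at every vertex of $\Gamma$ is a circle.
\end{definition}

Equivalently, the mapping cylinder of $\lambda$ is a compact surface $\Sigma$
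with boundary $P$ and spine $\Gamma$. In a surface diagram every edge of
$\Gamma$ has exactly two preimages, so the diagram is closed.

\begin{lemma}\label{lem:whitehead}
For a surface diagram, the Whitehead graph of $S\to\Theta$ is connected at
every vertex of $\Theta$.
\end{lemma}
\begin{proof}
This Whitehead graph has no isolated vertices, since $S\to\Theta$ is
surjective. The Whitehead graph of $\lambda$ maps to it, taking the edge
$x\in V(P)$ to the edge $\sigma(x)$. Suppose two elements of $V(S)$ have a
common neighbor $y\in V(\Gamma)$ in $\cV$. Then they are images of edges of
the Whitehead graph of $\lambda$ at $y$, which is connected, so they lie in
the same component. Thus, all the elements of $V(S)$ in a component of $\cV$
lie in one component of the Whitehead graph.
\end{proof}

\subsection{Stackings}

A \emph{stacking} of $w$ consists of a total order on $V(S)$ and, for each
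edge $a$ of $R$, a total order on the edges of $S$ over $a$, such that $s<t$
implies $\iota s<\iota t$ and $\tau s<\tau t$. Equivalently, it is a lift of
$w$ to an embedding of $S$ in $R\times\mathbb{R}$. Reversing all of the orders
gives another stacking.

\begin{theorem}[Louder and Wilton \cite{LouWil17}]\label{thm:stacking}
An immersed loop in a graph that is not a proper power has a stacking.
\end{theorem}

\section{The Euler Characteristic of a Diagram}\label{sec:euler}

In this section we prove the following theorem. Part (1) is the dependence
theorem of Louder and Wilton \cite{LouWil22}. We include its proof, which
comes at no extra cost. Part (2) is new.

\begin{theorem}\label{thm:inequality}
Consider a reduced, closed diagram of degree $N$ with pushout $\Theta$.
\begin{enumerate}
\item $\chi(\Gamma)+N-1\leq\chi(\Theta)$.
\item If it is a surface diagram and $N\geq 4$ is even, then
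$\chi(\Gamma)+\frac N2\leq 2\chi(\Theta)$.
\end{enumerate}
\end{theorem}

If $N=1$ then $\Theta=\Gamma$ and there is nothing to prove. Until the end of
Section~\ref{sec:proofinequality}, fix a reduced, closed diagram with
$N\geq 2$.

\subsection{Cycle Spaces}

For a finite graph $\mathcal G$, let $Z(\mathcal G)$ be its space of
1--cycles with coefficients in $\Ft$. Counting edges, vertices and components
gives
\begin{align*}
\dim Z(\cV)&=|V(P)|-|V(S)|-|V(\Gamma)|+|V(\Theta)|,\\
\dim Z(\cE)&=|E(P)|-|E(S)|-|E(\Gamma)|+|E(\Theta)|.
\end{align*}
Since $\chi(P)=\chi(S)=0$, we get
\begin{equation}\label{eq:difference}
\dim Z(\cV)-\dim Z(\cE)=\chi(\Theta)-\chi(\Gamma).
\end{equation}

For a vertex or edge $s$ of $S$, let $U_s$ be the $N$--dimensional space of
functions $\sigma^{-1}(s)\to\Ft$. The set $\sigma^{-1}(s)$ is the set of edges
of $\cV$ or $\cE$ incident to $s$. A cycle $z$ is therefore determined by its
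\emph{coordinates} $z_s\in U_s$.

Let $s$ be an edge of $S$ over $a$, and let $\partial\in\{\iota,\tau\}$. Since
$\sigma$ is a covering, $\partial$ identifies $U_s$ with $U_{\partial s}$.
Since $w$ is an immersion, $\partial$ is injective on the edges of $S$ over
$a$. Therefore the induced map
\[\partial_*\colon Z(\cE_a)\to Z(\cV)\]
has a simple description: it copies the coordinate at $s$ to the coordinate
at $\partial s$, for each $s$ over $a$, and sets all other coordinates equal
to zero.

Choose subspaces $L_s\subset U_s$ in one of two ways:
\begin{enumerate}
\item[(a)] $L_s=0$ for all $s$, or
\item[(b)] $L_s$ is the line of constant functions for all $s$.
\end{enumerate}
Let $Z^L(\cdot)\subset Z(\cdot)$ be the subspace of cycles $z$ such that
$z_s\in L_s$ for every $s$, and let $\overline Z(\cdot)=Z(\cdot)/Z^L(\cdot)$.
Define
\[\Delta=\dim\overline Z(\cV)-\dim\overline Z(\cE).\]
With choice (a), $\Delta$ is given by \eqref{eq:difference}. The next lemma is
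the source of the factor of 2.

\begin{lemma}\label{lem:constant}
For a surface diagram of even degree, and with choice (b),
\[\Delta\leq 2\chi(\Theta)-\chi(\Gamma)\qquad\text{and}\qquad
\dim\overline Z(\cE)=\Big(\frac N2-1\Big)|w|.\]
\end{lemma}
\begin{proof}
A 1--chain in $\cE$ all of whose coordinates are constant is the same thing as
a function $c\colon E(S)\to\Ft$. The cycle condition at elements of $E(S)$ is
automatic, because $N$ is even. An element of $E(\Gamma)$ has valence two in
$\cE$, and the cycle condition there says that $c$ takes the same value on its
two neighbors. Thus $Z^L(\cE)$ has a basis
$\{z^\epsilon\}_{\epsilon\in E(\Theta)}$, where $z^\epsilon$ is the sum of all
edges in the component $\epsilon$ of $\cE$. Since $|E(P)|=N|w|$ and
$|E(\Gamma)|=\frac N2|w|$, the formula for $\dim\overline Z(\cE)$ follows.

Similarly, we regard elements of $Z^L(\cV)$ as functions $V(S)\to\Ft$, that
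is, as sets of edges in the Whitehead graph of $S\to\Theta$. The cycles
$\iota_*z^\epsilon$ and $\tau_*z^\epsilon$ belong to $Z^L(\cV)$. They are the
sets of edges of the Whitehead graph incident to the two ends of $\epsilon$.
Hence $Z^L(\cV)$ contains all coboundaries of the Whitehead graph. That graph
has $2|E(\Theta)|$ vertices, and it has $|V(\Theta)|$ components by
Lemma~\ref{lem:whitehead}. Therefore
\[\dim Z^L(\cV)-\dim Z^L(\cE)\geq
\big(2|E(\Theta)|-|V(\Theta)|\big)-|E(\Theta)|=-\chi(\Theta).\]
Subtracting this from \eqref{eq:difference} gives the bound on $\Delta$.
\end{proof}

\subsection{Leading Coordinates}

Fix a stacking. Put $Z_s=Z(\cV)$ if $s$ is a vertex of $S$, and
$Z_s=Z(\cE_a)$ if $s$ is an edge of $S$ over $a$. Define the space of
\emph{leading coordinates at $s$} to be
\[A_s=\{z_s+L_s\mid z\in Z_s\text{ and }z_t\in L_t\text{ for all }t>s\}
\subset U_s/L_s.\]
These are the successive quotients of filtrations of $\overline Z(\cV)$ and of
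the $\overline Z(\cE_a)$, so
\begin{equation}\label{eq:graded}
\dim\overline Z(\cV)=\sum_{v\in V(S)}\dim A_v,\qquad
\dim\overline Z(\cE)=\sum_{s\in E(S)}\dim A_s.
\end{equation}

\begin{lemma}\label{lem:updown}
For any two edges $s$ and $t$ of $S$ we have $\Delta\geq\dim A_s-\dim A_t$.
\end{lemma}
\begin{proof}
Let $e$ be an edge of $S$ and $\partial\in\{\iota,\tau\}$. Suppose $z\in Z_e$
has $z_{e'}\in L_{e'}$ for all $e'>e$. Since $\partial$ preserves the order,
the coordinate of $\partial_*z$ at a vertex $v>\partial e$ is either zero or a
copy of $z_{e'}$ for some $e'>e$. In both cases it lies in $L_v$. The
coordinate of $\partial_*z$ at $\partial e$ is a copy of $z_e$. Thus
$\dim A_e\leq\dim A_{\partial e}$.

List the edges of $S$ in cyclic order as $e_i$, for $i\in\ZZ/|w|$. Let $v_i$
be the vertex between $e_i$ and $e_{i+1}$, and let $\alpha_i=\dim A_{e_i}$. We
have shown that $\dim A_{v_i}\geq\max\{\alpha_i,\alpha_{i+1}\}$. By
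\eqref{eq:graded},
\[\Delta=\sum_i(\dim A_{v_i}-\alpha_i)
\geq\sum_i\max\{\alpha_{i+1}-\alpha_i,\,0\}
\geq\max_i\alpha_i-\min_i\alpha_i.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:block}
After possibly reversing the stacking, there is an edge $s$ of $S$ such that
$A_s$ contains the image of every element of $U_s$ whose values sum to zero.
\end{lemma}
\begin{proof}
The graph $\cE$ is bipartite and has no multiple edges. All of its vertices
have valence at least two, since $N\geq 2$ and the diagram is closed. Choose a
block $\mathcal B$ of $\cE$ that contains at most one cut vertex of $\cE$. It
is not a single edge, since there are no vertices of valence one. Hence
$\mathcal B$ is 2--connected and contains at least two elements of $E(S)$.
These all lie over the same edge of $R$. The greatest and the least of them
are not both cut vertices. After possibly reversing the stacking, the
greatest, $s$, is not a cut vertex.

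All $N$ edges of $\cE$ incident to $s$ then lie in $\mathcal B$. Since
$\mathcal B\setminus\{s\}$ is connected, any two of them lie on an embedded
circle in $\mathcal B$. This circle is a cycle whose coordinates vanish at all
$t>s$, and whose coordinate at $s$ is the indicator function of the two chosen
edges. Such functions span the space of functions with sum zero.
\end{proof}

\subsection{The Inequalities}\label{sec:proofinequality}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
Choose the stacking and the edge $s$ as in Lemma~\ref{lem:block}.

For (1), make choice (a). Then $\dim A_s\geq N-1$. Let $t$ be the least edge
of $S$ over some edge of $R$. A cycle whose only non-zero coordinate is at $t$
would be supported on the edges of $\cE$ incident to $t$. These form a tree,
because the diagram is reduced. So $A_t=0$. Now apply Lemma~\ref{lem:updown}
and \eqref{eq:difference}.

For (2), make choice (b). Then $\dim A_s\geq N-2$. By Lemma~\ref{lem:constant}
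and \eqref{eq:graded}, the average of $\dim A_t$ over all edges $t$ of $S$ is
the integer $\frac N2-1$. Since $N\geq 4$, the value at $s$ is strictly above
average. Therefore some edge $t$ has $\dim A_t\leq\frac N2-2$. By
Lemma~\ref{lem:constant} and Lemma~\ref{lem:updown},
\[2\chi(\Theta)-\chi(\Gamma)\geq\Delta\geq(N-2)-\Big(\frac N2-2\Big)
=\frac N2.\qedhere\]
\end{proof}

\subsection{Surface Diagrams of Degree Two}

In degree two the corresponding inequality is the classical bound on the rank
of a free quotient of a closed surface group. We need the case of equality.

\begin{lemma}\label{lem:degreetwo}
Consider a surface diagram of degree two, with surface $\Sigma$. Let
$\Sigma^+$ be the closed surface obtained from $\Sigma$ by identifying points
of $P=\partial\Sigma$ that have the same image in $S$. Then
$\chi(\Gamma)\leq 2\chi(\Theta)$. If equality holds then $\Sigma^+$ bounds a
handlebody with spine $\Theta$, in which the simple closed curve
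$S\subset\Sigma^+$ is homotopic to the loop $S\to\Theta$.
\end{lemma}
\begin{proof}
The surface $\Sigma$ contains a properly embedded arc dual to each edge of
$\Gamma$, transversely oriented by that edge. These arcs cut $\Sigma$ into
discs, one for each vertex of $\Gamma$. In $\Sigma^+$ the arcs join up to form
disjoint, two-sided simple closed curves, one for each component of $\cE$. The
discs join up to form the complementary pieces of these curves, one for each
component of $\cV$. Thus $\Theta$ is the dual graph of this system of curves.

A piece with $\delta$ boundary circles has Euler characteristic at most
$2-\delta$, with equality if and only if it is planar. Summing over the pieces
gives
\[\chi(\Gamma)=\chi(\Sigma^+)\leq 2|V(\Theta)|-2|E(\Theta)|=2\chi(\Theta).\]
If equality holds then all pieces are planar. Take a ball for each piece,
containing the piece in its boundary, and join the balls by a 1--handle for
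each curve. This is the desired handlebody.
\end{proof}

\section{Recognizing the Free Group}\label{sec:generation}

A subgroup of $F$ of rank $r$ that surjects onto $G$ need not be all of $F$,
since generators can be multiplied by conjugates of $w^n$. We show that this
cannot happen if $w$ crosses every edge of a graph representing the subgroup
at least twice. The proof uses Stallings folds \cite{Sta83}. For related
arguments see Pride \cite{Pri77} and Louder and Wilton \cite{LouWil21}.

\begin{proposition}\label{prop:generation}
Suppose that $w$ factors as $S\to\Theta\to R$, where $\Theta$ is a connected
graph of rank $r$ and $S$ crosses every edge of $\Theta$ at least twice. If
$\pi_1(\Theta)\to G$ is surjective then $\pi_1(\Theta)\to F$ is an
isomorphism.
\end{proposition}

Fix such a $\Theta$ for the rest of this section.

\subsection{Enlargements}

\begin{definition}
An \emph{enlargement with $m$ circles} consists of:
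\begin{itemize}
\item a finite connected graph $\Gamma$ and a factorization
$\Theta\to\Gamma\to R$, and
\item circles $C_1,\dots,C_m$, with coverings $C_i\to S$ of degrees
$d_i\geq 1$, and lifts $C_i\to\Gamma$ of the maps $C_i\to S\to R$.
\end{itemize}
Let $C_0=S$, mapping to $\Gamma$ through $\Theta$. We require that no two
distinct edges of $P=C_0\sqcup\dots\sqcup C_m$ have the same image in $\Gamma$
and also the same image in $S$.
\end{definition}

\begin{lemma}\label{lem:collapse}
An enlargement with $m$ circles has $\rank\Gamma\geq r+m$. Suppose that
equality holds and $d_i\geq 2$ for all $i\geq 1$. Then, after renumbering
$C_1,\dots,C_m$, there are connected subgraphs
$\Gamma_0\subset\dots\subset\Gamma_m=\Gamma$ such that $\Gamma_i$ contains the
image of $C_i$ and, for $i\geq 1$, is obtained from $\Gamma_{i-1}$ by adding
one edge, which $C_i$ crosses exactly once.
\end{lemma}
\begin{proof}
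Suppose some edge is crossed exactly once by $P$. The circle that crosses it
is not $C_0$, since $C_0$ crosses each edge in its image at least twice. The
edge is non-separating, since a loop crosses it once. Delete the edge and the
circle. This gives an enlargement in which the rank and the number of circles
have both dropped by one.

Repeat this as long as possible. Suppose we stop after $j$ steps, with a graph
$\Gamma'$. Let $d$ be the sum of the degrees of the remaining circles other
than $C_0$, so that $d\geq m-j$. Let $\Gamma''\subset\Gamma'$ be the union of
the images of the remaining circles, including $C_0$. Since $\Gamma'$ is
connected and $\Gamma''$ is non-empty,
\[\chi(\Gamma'')\geq\chi(\Gamma')=1-\rank\Gamma+j.\]

The remaining circles and $\Gamma''$ form a reduced, closed diagram of degree
$d+1$. Let $\Theta''$ be its pushout. The map $\Theta\to R$ factors through
$\Gamma''$, hence through $\Theta''$, so $\pi_1(\Theta'')$ surjects onto $G$.
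By (G5), $\chi(\Theta'')\leq 1-r$. Theorem~\ref{thm:inequality}\,(1) now gives
\[\rank\Gamma\geq r+j+d\geq r+m.\]
If equality holds then $d=m-j$. If, in addition, every $d_i\geq 2$, then
$j=m$. The graphs $\Gamma_i$ are the stages of the deletion process, in
reverse order.
\end{proof}

\subsection{Folding}

\begin{proof}[Proof of Proposition~\ref{prop:generation}]
Let $H$ be the image of $\pi_1(\Theta)$ in $F$. Since $H$ surjects onto $G$,
the group $F$ is generated by $H$ and finitely many conjugates of $w^n$. Let
$k$ be the least number of conjugates that suffices. If $k=0$ we are done,
since a surjection between free groups of rank $r$ is an isomorphism. Suppose
$k\geq 1$.

Consider enlargements with $k$ circles, all of degree $n$, such that:
\begin{itemize}
\item $\rank\Gamma=r+k$,
\item $\pi_1(\Gamma)\to F$ is surjective, and
\item $\pi_1(\Theta)$ maps isomorphically onto a free factor of
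$\pi_1(\Gamma)$.
\end{itemize}
These exist: for each of the $k$ conjugates $gw^ng^{-1}$, attach to the base
vertex of $\Theta$ a path labeled $g$ that ends on an embedded circle labeled
$w^n$. Choose one in which $\Gamma$ has as few edges as possible.

\begin{claim}\label{claim:vertices}
No two distinct vertices of $P$ have the same image in $\Gamma$ and also the
same image in $S$.
\end{claim}
\begin{claimproof}
Suppose $x$ and $x'$ are such vertices, with image $v\in V(\Gamma)$.

Suppose they lie on the same circle. It is not $C_0$, which has degree one.
Cut the circle at $x$ and $x'$, and close up each of the two resulting arcs.
This gives two circles that cover $S$ and map to $\Gamma$. The edges of $P$
and their images are unchanged. We obtain an enlargement of rank $r+k$ with
$k+1$ circles, contradicting Lemma~\ref{lem:collapse}.

Otherwise, number the circles and choose subgraphs $\Gamma_i$ as in
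Lemma~\ref{lem:collapse}. Say $x\in C_i$ and $x'\in C_j$, with $0\leq j<i$.
Let $H_l$ be the image of $\pi_1(\Gamma_l)$ in $F$. The group
$\pi_1(\Gamma_0)$ has rank $r$ and contains $\pi_1(\Theta)$ as a free factor,
so $H_0=H$. For $l\geq 1$, the group $H_l$ is generated by $H_{l-1}$ and one
conjugate of $w^n$.

Now, $\pi_1(\Gamma_i,v)$ is generated by $\pi_1(\Gamma_{i-1},v)$ and the loop
$C_i$ based at $x$. This loop is labeled $u^n$, for some cyclic permutation
$u$ of $w$. The loop $C_j$ based at $x'$ lies in $\Gamma_{i-1}$ and is labeled
$u$ or $u^n$, because $x$ and $x'$ have the same image in $S$. Hence
$H_i=H_{i-1}$. It follows that $F=H_k$ is generated by $H$ and $k-1$
conjugates of $w^n$, contradicting the choice of $k$.
\end{claimproof}

The surjection $\pi_1(\Gamma)\to F$ is not injective, because
$\rank\Gamma>r$. So $\Gamma\to R$ is not an immersion, and there are distinct
edges $e$ and $e'$ of $\Gamma$ with the same image in $R$ and with
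$\partial e=\partial e'$ for some $\partial\in\{\iota,\tau\}$. Fold them
together.

The result is again an enlargement with $k$ circles. Indeed, suppose that
edges $y$ and $y'$ of $P$ map to $e$ and $e'$ and have the same image in $S$.
Since $P\to S$ is a covering, $\partial y\neq\partial y'$. This contradicts
Claim~\ref{claim:vertices}.

If $e$ and $e'$ have both endpoints in common then the fold reduces the rank
to $r+k-1$, contradicting Lemma~\ref{lem:collapse}. Otherwise, the fold is a
homotopy equivalence, contradicting the minimality of the number of edges.
\end{proof}

\section{Actions on 3--Manifolds}\label{sec:actions}

In Sections \ref{sec:boundary}--\ref{sec:handlebody} we assume that $w$ is not
contained in a proper free factor of $F$, and that $G$ acts smoothly, properly
and cocompactly on a contractible 3--manifold $M$.

\subsection{The Boundary Orbifold}\label{sec:boundary}

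Let $G_0<G$ be a torsion-free subgroup of finite index that preserves the
orientation of $M$. Choose an equivariant map $\phi\colon M\to X$. It induces
a homotopy equivalence $M/G_0\to X/G_0$ of compact aspherical spaces, so
$\phi$ is a proper homotopy equivalence.

\begin{lemma}\label{lem:boundary}
$\partial M$ is a non-empty union of planes. Every finite subgroup of $G$ that
preserves one of these planes acts on it faithfully, as a group of rotations.
The quotient $B=\partial M/G$ is a closed 2--orbifold whose only singular
points are cone points, and $\chi(B)=2(1-r+\frac1n)$.
\end{lemma}
\begin{proof}
$M/G_0$ is homotopy equivalent to a 2--complex, so it has non-empty boundary.
No component of $\partial M$ is a sphere, since $M$ is contractible and not
compact. By (G4), $G_0$ is one-ended, so the Loop Theorem implies that
$\partial M/G_0$ is $\pi_1$--injective in $M/G_0$. Thus, the components of
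$\partial M$ are planes.

The fixed set in $M$ of a non-trivial element of $G$ is compact, since the
proper map $\phi$ sends it to at most one point. A finite group action on the
plane is conjugate to a linear one. Therefore no non-trivial element acts on a
boundary plane as the identity or as a reflection.

Finally, $\chi(\partial M/G_0)=2\chi(M/G_0)$, as for any compact 3--manifold.
Divide by $[G:G_0]$ and apply (G3).
\end{proof}

\subsection{Pictures}

\begin{definition}
A \emph{picture} consists of the following data:
\begin{itemize}
\item Disjoint closed discs $D_1,\dots,D_b\subset B$, each containing at most
one cone point, whose interiors contain all of the cone points. We write
$\Sigma$ for the complement of their interiors and $\widetilde\Sigma$ for its
preimage in $\partial M$.
\item An equivariant map $\widetilde\Sigma\to X^{(1)}$, inducing a map
$\psi\colon\Sigma\to R$.
\item A covering $\sigma\colon\partial\Sigma\to S$ such that
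$\psi|_{\partial\Sigma}=w\circ\sigma$.
\end{itemize}
Let $d_i\geq 1$ be the number of sheets of $\partial D_i\to S$. The
\emph{degree} of the picture is $N=\sum_i d_i$.
\end{definition}

Every component of $\Sigma$ has non-empty boundary. Otherwise, it would be a
closed aspherical surface whose fundamental group injects into $G$ by a
homomorphism that factors through $F$. In particular, $N\geq 1$.

\begin{lemma}\label{lem:pictures}
Pictures exist, and every picture satisfies
\[\chi(\Sigma)\geq 2(1-r)-\frac{N-2}{n}.\]
If equality holds then every $d_i$ divides $n$.
\end{lemma}
\begin{proof}
Delete from $B$ a small disc about each cone point and one extra disc in each
component. The fundamental group of each component of the resulting surface is
free, with a basis that includes loops around the cone points. The covering by
$\partial M$ determines a homomorphism from this group to $G$. By (G1), we can
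lift it to $F$ in such a way that the loops around cone points go to
conjugates of non-zero powers of $w$. Realize the lifts by a map to $R$. The
boundary of an extra disc is trivial in $G$, so it maps to a product of
conjugates of $w^{\pm n}$. Therefore the map extends over the complement of
finitely many discs in the extra disc, with boundaries labeled $w^{\pm n}$.
This gives a picture.

Given any picture, let $k_i$ be the order of the cone point in $D_i$, with
$k_i=1$ if there is none. Then $w^{k_id_i}$ is trivial in $G$, so $n$ divides
$k_id_i$ and $1/k_i\leq d_i/n$. Hence
\[2\Big(1-r+\frac1n\Big)=\chi(B)=\chi(\Sigma)+\sum_i\frac1{k_i}
\leq\chi(\Sigma)+\frac Nn.\]
Equality implies that $k_id_i=n$ for all $i$.
\end{proof}

From now on, fix a picture of least degree.

\begin{lemma}\label{lem:reduced}
There is a reduced surface diagram with surface $\Sigma$ and covering
$\sigma\colon P=\partial\Sigma\to S$, such that $\Sigma\to\Gamma\to R$ is
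homotopic to $\psi$ relative to $\partial\Sigma$.
\end{lemma}
\begin{proof}
We first rule out compressions.

\begin{claim}\label{claim:incompressible}
A simple closed curve $c$ in the interior of $\Sigma$ whose image in $R$ is
null-homotopic bounds a disc in $\Sigma$.
\end{claim}
\begin{claimproof}
The curve lifts homeomorphically to a simple closed curve in $\partial M$,
which bounds a disc $D$. The lift is disjoint from its translates by
non-trivial elements of $G$. Since the action is proper, no translate of $D$
is properly contained in $D$. So the translates of $D$ are disjoint, and $c$
bounds a disc in $B$ without cone points. If this disc contained some of the
$D_i$ then we could discard them and redefine $\psi$ on the disc by a
null-homotopy of $\psi|_c$. That would reduce the degree.
\end{claimproof}

Homotope $\psi$, relative to the boundary, to be transverse to the midpoints
of the edges of $R$. The preimage of the midpoints is a union of circles and
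properly embedded arcs. By Claim~\ref{claim:incompressible} the circles bound
discs, so, as $R$ is aspherical, they can be removed by a further homotopy.

Cut $\Sigma$ along the arcs. Each piece maps null-homotopically to $R$, so
every simple closed curve in it bounds a disc in $\Sigma$. Such a disc misses
the arcs, because the arcs reach $\partial\Sigma$. Therefore each piece is a
disc. Its boundary alternates between arcs and segments of $\partial\Sigma$,
and each such segment contains one vertex of $P$. Let $\Gamma$ be the graph
dual to the arcs. This gives a surface diagram with the required homotopy
property.

Suppose the diagram is not reduced. Then there is an arc $\alpha$ whose
endpoints have the same image in $S$. Say they lie on $\partial D_i$ and
$\partial D_j$. Orient $\partial\Sigma$ by pulling back an orientation of $S$.
Then $\partial\Sigma$ crosses $\alpha$ in the same transverse direction at
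both ends. Let $U$ be a regular neighborhood of $D_i\cup\alpha\cup D_j$ in
$B$. The restriction of $\psi$ to
$\partial D_i\cup\alpha\cup\partial D_j$ factors through $S$. Hence, the
stabilizer of a component of the preimage of $U$ in $\partial M$ is conjugate
into $\langle w\rangle$. By Lemma~\ref{lem:boundary}, it is a finite group of
rotations of a plane. So $U$ is orientable and contains at most one cone
point.

If $i=j$ then the condition on transverse directions says that $U$ is a
M\"obius band, which is a contradiction. If $i\neq j$ then $U$ is a disc, and
the same condition says that $\partial D_i$ and $\partial D_j$ are oppositely
oriented in $U$. Thus $\partial U$ maps to a conjugate of
$w^{\pm(d_i-d_j)}$. If $d_i\neq d_j$ then, after a homotopy of $\psi$ near
$\partial U$, we can replace $D_i$ and $D_j$ by $U$. If $d_i=d_j$ then
$\partial U$ is null-homotopic in $R$, so $U$ contains no cone point, and we
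can discard both discs and redefine $\psi$ on $U$. In both cases the degree
drops, which is a contradiction.
\end{proof}

Let $\Theta$ be the pushout of this diagram.

\subsection{The Rank of the Pushout}

\begin{lemma}\label{lem:onto}
The degree $N$ is even, and $\pi_1(\Theta)\to G$ is surjective. If $G$
preserves the orientation of $M$ then $\Sigma$ is oriented, and the signed
degree of $\sigma\colon\partial\Sigma\to S$ is zero.
\end{lemma}
\begin{proof}
Let $\widetilde P$, $\widetilde\Gamma$ and $\widetilde\Theta$ be the pullbacks
of the covering $X^{(1)}\to R$ to $P$, $\Gamma$ and $\Theta$. Then
$\widetilde P=\partial\widetilde\Sigma$, the graph $\widetilde\Gamma$ is a
spine of $\widetilde\Sigma$, and $\widetilde P\to\widetilde S$ is an
$N$--sheeted covering.

Each component of $\widetilde P$ bounds a disc in $\partial M$, and each
component of $\widetilde S$ bounds a 2--cell of $X$. By coning, we extend
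$\widetilde\Sigma\to X^{(1)}$ to an equivariant map
$\Psi\colon\partial M\to X$. It is equivariantly homotopic, hence properly
homotopic, to $\phi|_{\partial M}$.

We use locally finite homology with coefficients in $\Ft$. A set $\mathcal A$
of components of $\partial M$ has a fundamental class
$[\mathcal A]\in H_2^{lf}(\partial M)$. From the exact sequence
\[\Ft=H_3^{lf}(M,\partial M)\to H_2^{lf}(\partial M)\to H_2^{lf}(M)\]
and the fact that $\phi$ is a proper homotopy equivalence, we see that
$\Psi_*[\mathcal A]=0$ if and only if $\mathcal A$ is empty or consists of all
the components.

Since $X$ is 2--dimensional, a class in $H_2^{lf}(X)$ is just a cellular
cycle. The coefficient of $\Psi_*[\mathcal A]$ on a 2--cell is the number,
modulo 2, of sheets of $\widetilde P$ that lie in $\mathcal A$ and cover the
corresponding component of $\widetilde S$. Taking $\mathcal A$ to be
everything shows that $N$ is even. The same argument with integer coefficients
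proves the statement about the signed degree.

Let $K$ be a component of $\widetilde\Theta$. Each component of $\partial M$
contains exactly one component of $\widetilde\Gamma$. Let $\mathcal A$ be the
set of those for which this component maps into $K$. It is non-empty, because
$\Gamma\to\Theta$ is surjective. The two maps from $\widetilde P$ to
$\widetilde\Theta$, through $\widetilde\Gamma$ and through $\widetilde S$,
agree. So a component of $\widetilde P$ lies in $\mathcal A$ if and only if
the component of $\widetilde S$ that it covers maps into $K$. Thus, over each
component of $\widetilde S$, the number of sheets in $\mathcal A$ is $0$ or
$N$. It follows that $\Psi_*[\mathcal A]=0$, so $\mathcal A$ is everything and
$K=\widetilde\Theta$. Connectedness of $\widetilde\Theta$ is equivalent to
surjectivity of $\pi_1(\Theta)\to G$.
\end{proof}

\subsection{Finding the Handlebody}\label{sec:handlebody}

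\begin{proposition}\label{prop:necessary}
The element $w$ is $n$--geometric. If $G$ preserves the orientation of $M$
then $w$ is orientably geometric.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:onto} and (G5), $N$ is even and $\chi(\Theta)\leq 1-r$.
Recall that $\chi(\Gamma)=\chi(\Sigma)$. If $N\geq 4$ then
Lemma~\ref{lem:pictures} and Theorem~\ref{thm:inequality}\,(2) give
\[2(1-r)-\frac{N-2}{n}\leq\chi(\Gamma)\leq 2(1-r)-\frac N2.\]
This is impossible, since $n\geq 2$. Therefore $N=2$.

Now Lemma~\ref{lem:pictures} and Lemma~\ref{lem:degreetwo} give
\[2(1-r)\leq\chi(\Gamma)\leq 2\chi(\Theta)\leq 2(1-r),\]
so equality holds throughout. Thus $\Theta$ has rank $r$, and $S\to\Theta$ is
represented by a simple closed curve on the boundary $\Sigma^+$ of a
handlebody $V$ with spine $\Theta$. The diagram is reduced and closed, so $S$
crosses every edge of $\Theta$ at least twice. By
Proposition~\ref{prop:generation}, $\pi_1(V)=\pi_1(\Theta)\to F$ is an
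isomorphism. Hence $w$ is geometric.

If $\partial\Sigma$ has two components then the curve $S\subset\Sigma^+$ is
two-sided. Otherwise $d_1=2$, and the equality case of
Lemma~\ref{lem:pictures} shows that $n$ is even. So $w$ is $n$--geometric.

If $G$ preserves orientation then, by Lemma~\ref{lem:onto}, $\partial\Sigma$
has two components, which map to $S$ with signed degrees $1$ and $-1$. Then
$\Sigma^+$ is orientable, and so is $V$.
\end{proof}

\subsection{The Characterization}

The converse is a standard application of hyperbolization. We use three known
theorems.
\begin{itemize}
\item (Thurston, see \cite{Mor84}.) A compact, orientable, irreducible
3--manifold with non-empty boundary and infinite hyperbolic fundamental group
is diffeomorphic to $(\HH^3\cup\Omega)/\Lambda$, where $\Lambda$ is a convex
cocompact Kleinian group with domain of discontinuity $\Omega$.
\item (Marden \cite{Mar74}.) A quasiconformal homeomorphism between the
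non-empty domains of discontinuity of two torsion-free convex cocompact
Kleinian groups that conjugates one group to the other extends to a
quasiconformal homeomorphism of the sphere.
\item (Sullivan \cite{Sul81}, Tukia \cite{Tuk80}.) A group of uniformly
quasiconformal homeomorphisms of the sphere is quasiconformally conjugate to a
group of M\"obius transformations.
\end{itemize}

\begin{proposition}\label{prop:sufficient}
If $w$ is $n$--geometric then $G$ is isomorphic to a convex cocompact subgroup
of $\Isom(\HH^3)$. If $w$ is orientably geometric then this subgroup can be
chosen in $\PSL_2(\CC)$.
\end{proposition}
\begin{proof}
Let $V$ and $\gamma$ be as in Definition~\ref{def:geometric}, and let
$\widetilde V\to V$ be the regular cover with deck group $G$. Since $\gamma$
is two-sided or $n$ is even, each component of the preimage of $\gamma$ has an
annular neighborhood $S^1\times[-1,1]$ in $\partial\widetilde V$. A generator
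of its stabilizer acts by $(z,t)\mapsto(e^{2\pi i/n}z,\pm t)$, and this action
extends over $D^2\times[-1,1]$. Attach 2--handles equivariantly along all of
these annuli. We get a 3--manifold $M$, homotopy equivalent to $X$, on which
$G$ acts smoothly, properly and cocompactly. The action on $\partial M$ is
faithful. It preserves orientation if $V$ is orientable.

Let $G_0$ be a torsion-free, orientation-preserving, normal subgroup of finite
index in $G$. Then $M/G_0$ is aspherical, hence irreducible by the Poincar\'e
Conjecture. By Thurston's theorem we can identify $G_0$ with a convex
cocompact Kleinian group and $M$ with $\HH^3\cup\Omega$.

Each $g\in G$ induces a diffeomorphism of the compact manifold $M/G_0$.
Therefore it acts on $\Omega$ quasiconformally, either preserving orientation
everywhere or reversing it everywhere, and it normalizes $G_0$. By Marden's
theorem, applied after composing with a reflection if necessary, it extends to
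a quasiconformal homeomorphism of the sphere. The extension is unique because
$\Omega$ is dense, so we get a faithful action of $G$ on the sphere. The
dilatation of $g$ depends only on the coset $gG_0$. By the theorem of Sullivan
and Tukia, the action is quasiconformally conjugate to a M\"obius action. A
quasiconformal conjugate of $G_0$ is convex cocompact, hence so is the finite
extension $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Proposition~\ref{prop:necessary} shows that (1) implies (3), and
Proposition~\ref{prop:sufficient} shows that (3) implies (2). To see that (2)
implies (1), consider the action on the union of $\HH^3$ and the domain of
discontinuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kleinian}]
Proposition~\ref{prop:sufficient} shows that (3) implies (2), and (2) clearly
implies (1).

Assume (1). Write $F=F'*F''$, where $F'$ is the smallest free factor
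containing $w$. It suffices to show that $w$ is orientably geometric in $F'$,
since we can then add orientable 1--handles away from the curve. This is clear
if $F'$ is cyclic, for then $w$ generates $F'$.

Otherwise, $G'=F'/\ncl{w^n}$ is a free factor of $G$, so it is a finitely
generated Kleinian group. By the compact core theorem for orbifolds of Feighn
and Mess \cite{FeiMes91}, $G'$ acts cocompactly on a simply connected
3--dimensional submanifold of $\HH^3$. After filling in any boundary spheres
with balls, this submanifold is contractible. Apply
Proposition~\ref{prop:necessary} to $G'$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Deciding Discreteness}

Zieschang \cite{Zie65} showed that $w$ is orientably geometric if and only if,
in a basis minimizing its length, its Whitehead graph has a planar embedding
in which the cyclic orders at inverse vertices are opposite. See also
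\cite[Section~5]{Cas16}. This is a finite check, and it does not involve $n$.

\begin{corollary}
There is an algorithm that decides whether a finite one-relator presentation
of a group with torsion defines a Kleinian group. If $F/\ncl{w^n}$ is Kleinian
for one $n\geq 2$ then it is Kleinian for every $n\geq 2$, and $F/\ncl{w}$ is
the fundamental group of a 3--manifold obtained by attaching one 2--handle to
an orientable handlebody.
\end{corollary}

\subsection{Boundaries}

\begin{corollary}\label{cor:boundary}
Suppose $G$ does not split over a finite or two-ended subgroup. If $w$ is
$n$--geometric then $\partial G$ is a Sierpi\'nski carpet. Otherwise,
$\partial G$ is a Menger curve.
\end{corollary}
\begin{proof}
$G$ is one-ended and has virtual cohomological dimension two, so $\partial G$
is one-dimensional \cite{BesMes91}. Kapovich and Kleiner \cite{KapKle00} show
that a hyperbolic group with one-dimensional boundary and no such splitting
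either has boundary a Menger curve or a Sierpi\'nski carpet, or maps onto a
triangle group with finite kernel. The last case does not occur, because $G$
has infinite abelianization.

If $w$ is $n$--geometric then $\partial G$ is planar by
Theorem~\ref{thm:general}, so it is a carpet.

Conversely, suppose $\partial G$ is a carpet. Wise \cite{Wis21} showed that
$G$ has a finite index subgroup that acts geometrically on a CAT(0) cube
complex. Ha\"issinsky \cite{Hai15} showed that a hyperbolic group with this
property and with planar boundary is virtually a convex cocompact Kleinian
group. Since the boundary is a carpet, the Kleinian manifold is acylindrical.
So some finite index normal subgroup $G_0$ of $G$ is the fundamental group of
a compact hyperbolic 3--manifold with totally geodesic boundary. By Mostow
rigidity for such manifolds \cite{Fri04}, every automorphism of $G_0$ is
induced by a unique isometry of $\HH^3$. Conjugation therefore defines a
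homomorphism $G\to\Isom(\HH^3)$ that extends the inclusion of $G_0$. Its
kernel is finite, hence trivial by (G1). By Theorem~\ref{thm:general}, $w$ is
$n$--geometric.
\end{proof}

Discreteness can also be read from the boundary of $F$. The
\emph{decomposition space} $\mathcal D_w$ is the quotient of $\partial F$ in
which the two fixed points of each conjugate of $w$ are identified. The word
$w$ is \emph{rigid} if $\mathcal D_w$ is connected and has no cut points or
cut pairs. A rigid word lies in no proper free factor. Cashen
\cite[Section~5.1]{Cas16}, following Otal \cite{Ota92}, shows that a rigid
word is geometric if and only if $\mathcal D_w$ is planar. Combining this with
Theorem~\ref{thm:general} gives:

\begin{corollary}
Suppose $w$ is rigid and $n$ is even. Then $G$ is isomorphic to a convex
cocompact subgroup of $\Isom(\HH^3)$ if and only if $\mathcal D_w$ is planar.
\end{corollary}

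\subsection{Examples}

Let $w_{p,q}=a^{-q}b^{-1}a^pb\in\langle a,b\rangle$, with $0<p<q$. The
Baumslag--Solitar group $\langle a,b\mid w_{p,q}\rangle$ is not a 3--manifold
group \cite{JacSha79}. So $w_{p,q}$ is not represented by a two-sided simple
closed curve on the boundary of a handlebody. By Theorem~\ref{thm:kleinian},
none of the groups $\langle a,b\mid w_{p,q}^n\rangle$ with $n\geq 2$ is
Kleinian.

\begin{example}
The word $w_{1,2}$ is represented by a simple closed curve on the boundary of
a non-orientable handlebody \cite[Section~5]{Cas16}. By
Theorem~\ref{thm:general}, the group
$\langle a,b\mid (a^{-2}b^{-1}ab)^n\rangle$ is isomorphic to a convex
cocompact subgroup of $\Isom(\HH^3)$ if and only if $n$ is even. Thus, the
parity condition in Definition~\ref{def:geometric} cannot be dropped.
\end{example}

\begin{example}
The word $w_{2,3}$ is not geometric, although it becomes geometric after
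lifting to a finite index subgroup of the free group \cite{GorWil10,Cas16}. By
Theorem~\ref{thm:general}, for no $n\geq 2$ does
$\langle a,b\mid (a^{-3}b^{-1}a^2b)^n\rangle$ act smoothly, properly and
cocompactly on a contractible 3--manifold. Thus, geometricity cannot be
weakened to virtual geometricity in our theorems.
\end{example}

\end{document}
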